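\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BS}{\mathrm{BS}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Dehn Functions of Ascending HNN Extensions]{The Dehn Function of an Ascending HNN Extension of a Free Group is Linear, Quadratic or Exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65 (primary), 20E05, 20E06, 20F67 (secondary).}

\begin{abstract}
We determine the Dehn function of every finitely generated ascending HNN extension of a free group, answering a question of I.~Kapovich.
\end{abstract}

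\maketitle

\section{Introduction}

An injective endomorphism $\phi$ of a free group $F$ has an ascending HNN extension, or \emph{mapping torus},
\[
F\ast_\phi=\langle F,t \mid t^{-1}xt=\phi(x)\ \text{ for all } x\in F\rangle .
\]
These groups include the free-by-cyclic groups and the soluble Baumslag--Solitar groups $\BS(1,m)=\langle w,s\mid s^{-1}ws=w^m\rangle$. Feighn and Handel \cite{FH} proved that they are coherent, and Borisov and Sapir \cite{BS} proved that they are residually finite when $F$ has finite rank.

When $F$ has finite rank and $\phi$ is an automorphism, the Dehn function of $F\ast_\phi$ is known. Brinkmann \cite{Brink}, using the combination theorem of Bestvina and Feighn \cite{BF}, showed that the group is hyperbolic unless it contains $\Z^2$. Macura \cite{Mac} obtained a quadratic isoperimetric inequality for polynomially growing automorphisms, and Bridson and Groves \cite{BG} obtained one for all automorphisms.

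Without surjectivity the picture changes, since $\BS(1,2)$ has exponential Dehn function. In 2000 Kapovich \cite[Section~6]{Kap} asked which isoperimetric functions can occur for general injective $\phi$. Mutanguha \cite{Mut} settled the linear case: for $F$ of finite rank, $F\ast_\phi$ is hyperbolic exactly when it contains no $\BS(1,m)$ with $m\geq1$. At the other extreme, a subgroup $\BS(1,m)$ with $m\geq 2$ forces an exponential lower bound, by work of Gersten \cite{Ger}. This leaves the strictly ascending extensions which contain $\Z^2$ but no $\BS(1,m)$ with $m\geq2$. To our knowledge no subexponential isoperimetric inequality has been established for this class as a whole. We show that all these groups satisfy a quadratic one, and so complete the classification.

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated ascending HNN extension of a free group of any rank, and let $\delta$ be its Dehn function.
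\begin{enumerate}
\item If $G$ contains $\BS(1,m)$ for some $m\geq2$, then $\delta(n)\simeq 2^n$.
\item If $G$ contains no such subgroup but contains $\Z^2$, then $\delta(n)\simeq n^2$.
\item In the remaining case, $\delta(n)\simeq n$.
\end{enumerate}
\end{thm}

Part (2) comes from the following structural result together with the theorem of Bridson and Groves.

\begin{thm}\label{thm:relhyp}
Let $G$ be a finitely generated ascending HNN extension of a free group, and suppose that $G$ contains no $\BS(1,m)$ with $m\geq2$. Then $G$ is hyperbolic relative to finitely many subgroups of the form $F'\rtimes\Z$, where $F'$ is free of finite rank.
\end{thm}

We allow the peripheral collection to be $\{G\}$, which is sometimes unavoidable when $\phi$ is an automorphism. Relative hyperbolicity of ascending HNN extensions has also been studied by Krishna \cite{Kri}, in the setting of endomorphisms which preserve a free factor system, and by Linton \cite{Lin}, whose peripheral subgroups are the mapping tori of endomorphisms of finite-rank free groups. We use Linton's preprint only to pass from finite to infinite rank. In finite rank our main input is Mutanguha's construction of expanding maps of trees \cite{Mut}. The new step is Theorem~\ref{thm:linear}, a linear isoperimetric inequality for a locally infinite complex built from such a map. It is proved by a count in a planar graph and needs no combination theorem.

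Section~\ref{sec:dehn} fixes notation and states the general results that we quote. Section~\ref{sec:bs} treats the exponential case. In Section~\ref{sec:trees} we recall Mutanguha's theorem and bound the overlaps between translates of certain subtrees. Section~\ref{sec:complex} constructs the complex. In Section~\ref{sec:iso} we prove the isoperimetric inequality and deduce Theorems~\ref{thm:relhyp} and~\ref{thm:main}.

\section{Dehn Functions and Relative Hyperbolicity}\label{sec:dehn}

We follow the conventions of \cite{Bri}, to which we refer for the basic theory.

\begin{defn}
Let $K$ be a simply connected combinatorial $2$-complex and let $\gamma$ be an edge loop in $K$. A \emph{van Kampen diagram} for $\gamma$ is a finite contractible planar $2$-complex $D$ with a combinatorial map $D\to K$ that takes the boundary cycle of $D$ to $\gamma$. We write $\Area(\gamma)$ for the least number of $2$-cells in such a diagram.
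\end{defn}

A diagram of least area is \emph{reduced}: no two of its $2$-cells which share an edge are mapped to the same $2$-cell of $K$ as mirror images in that edge.

The \emph{Dehn function} $\delta_G(n)$ of a finitely presented group $G$ is the largest area of a loop of length at most $n$ in the Cayley $2$-complex of a finite presentation. For $g,g':\N\to\N$, the notation $g\preceq g'$ means that $g(n)\leq Cg'(Cn+C)+Cn+C$ for some constant $C$ and all $n$, and $g\simeq g'$ means that $g\preceq g'\preceq g$. The $\simeq$-class of $\delta_G$ depends only on $G$. It is linear if $G$ is hyperbolic, and otherwise $\delta_G(n)\succeq n^2$ \cite{Bow1}. In particular $\delta_G(n)\succeq n^2$ whenever $G$ contains $\Z^2$.

We need the following facts about relatively hyperbolic groups \cite{Bow2,Farb,Osin}. The first is a special case of \cite[Theorem~1.8]{MP}.

\begin{thm}\label{thm:criterion}
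Let $G$ act cellularly and cocompactly on a simply connected combinatorial $2$-complex $K$, with trivial edge stabilisers and finitely generated vertex stabilisers. Suppose that there is a constant $A$ such that every edge loop of length $n$ in $K$ has area at most $An$. Then $G$ is hyperbolic relative to representatives of the conjugacy classes of vertex stabilisers.
\end{thm}

\begin{thm}\label{thm:facts}
Let $G$ be a finitely generated group which is hyperbolic relative to subgroups $P_1,\ldots,P_l$.
\begin{enumerate}
\item Let $g(n)$ be one of $n$, $n^2$, $2^n$. If each $P_i$ is finitely presented with $\delta_{P_i}\preceq g$, then $G$ is finitely presented with $\delta_G\preceq g$ \textup{\cite{Farb,Osin}}.
\item If each $P_i$ is hyperbolic relative to a finite collection of subgroups, then $G$ is hyperbolic relative to the union of these collections \textup{\cite[Corollary~1.14]{DS}}.
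\end{enumerate}
\end{thm}

Finally we record the results on mapping tori mentioned in the introduction.

\begin{thm}\label{thm:fbc}
Let $P=F'\rtimes\Z$ with $F'$ free of finite rank. Then $\delta_P(n)\preceq n^2$ \textup{\cite{BG}}. If $P$ does not contain $\Z^2$, then $P$ is hyperbolic \textup{\cite{Brink}}.
\end{thm}

\begin{thm}[Linton \cite{Lin}]\label{thm:linton}
A finitely generated ascending HNN extension of a free group of arbitrary rank is hyperbolic relative to a finite, possibly empty, collection of subgroups, each of which is an ascending HNN extension of a free group of finite rank.
\end{thm}

\section{Baumslag--Solitar Subgroups}\label{sec:bs}

The results of this section are essentially known (see \cite{Ger,Kap}), and we include their short proofs. Let $G=F\ast_\phi$, where $F$ may have infinite rank, and let $\tau:G\to\Z$ be the homomorphism with $\tau(F)=0$ and $\tau(t)=1$. The relations
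\begin{equation}\label{eq:push}
xt=t\phi(x),\qquad t^{-1}x=\phi(x)t^{-1}\qquad(x\in F)
\end{equation}
show that every element of $G$ can be written as $t^iht^{-j}$ with $h\in F$ and $i,j\geq0$.

\begin{lem}\label{lem:bs}
The group $G$ contains $\BS(1,m)$ for some $m\geq2$ if and only if there are $w\in F\smallsetminus\{1\}$, $k\geq1$ and $m\in\Z$, with $|m|\geq2$, such that $\phi^k(w)$ is conjugate in $F$ to $w^m$.
\end{lem}

\begin{proof}
Suppose that $h^{-1}\phi^k(w)h=w^m$. Then $s=t^kh$ satisfies $s^{-1}ws=w^m$. Replacing $s$ by $s^2$ if necessary, we may assume that $m\geq2$. Every element of $\BS(1,m)$ has the form $s^iw^js^{-l}$. If such an element is trivial in $G$, then applying $\tau$ gives $i=l$, and hence $j=0$. So $\langle w,s\rangle\cong\BS(1,m)$.

Conversely, suppose that $s^{-1}ws=w^m$ in $G$, with $w\neq1$ and $m\geq2$. Then $\tau(w)=0$, so after conjugating we may assume that $w\in F$. Writing $s=t^iht^{-j}$, we find that $\phi^i(w)$ is conjugate in $F$ to $\phi^j(w)^m$. If $i\leq j$, then iterating this relation shows that $\phi^i(w)$ is an $m^l$-th power for every $l$, which is impossible in a free group. Thus $i>j$, and the element $\phi^j(w)$ has the required property with $k=i-j$.
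\end{proof}

\begin{prop}\label{prop:lower}
If $G$ is finitely presented and contains $\BS(1,m)$ for some $m\geq2$, then $\delta_G(n)\succeq 2^n$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:bs} and its proof there are $w\in F\smallsetminus\{1\}$, an integer $m\geq2$ and an element $s=t^kh$, with $k\geq1$ and $h\in F$, such that $s^{-1}ws=w^m$. Let $\psi$ be the injective endomorphism $x\mapsto s^{-1}xs$ of $F$. Roots in $F$ are unique, so we may assume that $w$ is not a proper power. Then $w\notin\psi(F)$, because $w=\psi(y)$ would give $\psi(y^m)=\psi(w)$ and hence $w=y^m$.

Fix a basis of $F$, and let $\mathcal P$ be the presentation of $G$ with one relator $t^{-1}xt\phi(x)^{-1}$ for each basis element $x$. Regard $w$ and $s$ as fixed words. For $n\geq1$ the word
\[
W_n=(s^{-n}ws^n)\,w\,(s^{-n}w^{-1}s^n)\,w^{-1}
\]
has length $O(n)$ and is trivial in $G$. Take a van Kampen diagram for $W_n$ over $\mathcal P$, and label each $t$-edge $(g,gt)$ by the coset $gF$. The two $t$-edges of a $2$-cell have the same label, so the label is constant along each $t$-corridor.

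The boundary cycle traverses exactly four edges $(g,gt)$ with $\tau(g)=-k$. They are given by
\[
g=s^{-1},\qquad s^{-1}w^{m^{n-1}},\qquad us^{-1},\qquad us^{-1}w^{-m^{n-1}},
\]
where $u=w^{m^n+1}$. Since $w^{m^n}\in\psi(F)$ and $w\notin\psi(F)$, we have $u\notin\psi(F)=s^{-1}Fs$. Hence $us^{-1}F\neq s^{-1}F$, and a corridor joins the first of the four edges to the second. One side of this corridor spells a word for $w^{m^{n-1}}$ in the basis of $F$, with one letter for each $2$-cell. The diagram therefore has at least $m^{n-1}$ cells.

The words $W_n$ involve only finitely many generators, and each relator of a given finite presentation of $G$ has finite area when rewritten over $\mathcal P$. So the $\mathcal P$-area of $W_n$ is at most a constant multiple of $n$ plus a constant multiple of its area in the finite presentation. The result follows.
\end{proof}

\begin{lem}\label{lem:upper}
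If $F$ has finite rank, then $\delta_G(n)\preceq2^n$.
\end{lem}

\begin{proof}
Let $L\geq2$ bound the lengths of the images of the basis elements under $\phi$. Given a word of length $n$, use \eqref{eq:push} to move the letters $t$ to the left and the letters $t^{-1}$ to the right, cancelling $t^{-1}t$ whenever it appears. The number of basis letters never exceeds $nL^n$, so at most $n^2L^n$ relators are used. The result has the form $t^iht^{-j}$. If it is trivial in $G$, then $i=j$ and $h$ is freely trivial.
\end{proof}

\section{Expanding Maps of Trees}\label{sec:trees}

Throughout this section and the next, $F$ has finite rank and $\phi$ is injective but not surjective. A \emph{free splitting} of $F$ is a minimal action of $F$ on a simplicial tree other than a point, without inversions and with trivial edge stabilisers. Such an action has finitely many orbits of edges, and its vertex stabilisers are proper free factors of $F$. We give every edge length $1$.

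The following is part of the structure theorem of Mutanguha \cite{Mut}, who calls $f$ an expanding relative immersion.

\begin{thm}[Mutanguha]\label{thm:mut}
There are a free splitting $T$ of $F$ and an injective map $f:T\to T$ such that
\begin{enumerate}
\item $f(gp)=\phi(g)f(p)$ for all $g\in F$ and $p\in T$;
\item $f$ takes vertices to vertices and edges to edge paths;
\item for every edge $e$, the length of $f^k(e)$ tends to infinity with $k$.
\end{enumerate}
\end{thm}

Fix $T$ and $f$. Choose integers $L\geq 2$ and $r\geq1$ such that, for every edge $e$, the path $f(e)$ has length at most $L$ and the path $f^r(e)$ has length at least $2$. For $k\geq1$ and $g\in F$, put
\[
H_k=\phi^k(F),\qquad T_k=f^k(T),\qquad J_k(g)=H_k\cap gH_kg^{-1}.
\]
Then $T_k$ is an $H_k$-invariant subtree of $T$ with finitely many $H_k$-orbits of edges. The group $J_k(g)$ is finitely generated, by Howson's theorem.

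\begin{lem}\label{lem:finite}
Fix $k\geq1$. There are only finitely many double cosets $H_kgH_k$ for which $T_k\cap gT_k$ contains an edge. If $J_k(g)$ contains a loxodromic element, then $T_k\cap gT_k$ contains its axis. If not, then $T_k\cap gT_k$ is bounded.
\end{lem}

\begin{proof}
To an edge $e$ of $T_k\cap gT_k$ assign the pair of orbits $(H_ke,\,H_kg^{-1}e)$. There are finitely many possible pairs. Suppose that $(g,e)$ and $(g',e')$ give the same pair, so that $e'=he$ and $g'^{-1}e'=h'g^{-1}e$ for some $h,h'\in H_k$. As edge stabilisers are trivial, $g'=hgh'^{-1}$. This proves the first assertion. Taking $g'=g$, it also shows that $J_k(g)$ has finitely many orbits of edges in $T_k\cap gT_k$.

The axis of a loxodromic element lies in every non-empty subtree that the element preserves, which gives the second assertion. If $J_k(g)$ has no loxodromic element, then it fixes a vertex of $T$. The finitely many orbits of edges in $T_k\cap gT_k$ then lie within a bounded distance of that vertex.
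\end{proof}

The next proposition is a form of the stabilisation of pullbacks, and the rank count in its proof goes back to \cite{Kap} and \cite{Mut}. Write $\bar r(H)=\max\{\rank H-1,0\}$. We use W.~D.~Neumann's inequality \cite{Neu}: for a finitely generated subgroup $H\leq F$,
\begin{equation}\label{eq:neumann}
\sum_{HgH\in H\backslash F/H}\bar r(H\cap gHg^{-1})\leq 2\,\bar r(H)^2 .
\end{equation}

\begin{prop}\label{prop:overlap}
Suppose that $F\ast_\phi$ contains no $\BS(1,m)$ with $m\geq2$. Then there are integers $k\geq1$ and $C\geq 0$ such that $T_k\cap gT_k$ has diameter at most $C$ for every $g\in F\smallsetminus\phi(F)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:finite} it is enough to find $k$ such that no $J_k(g)$ with $g\notin\phi(F)$ contains a loxodromic element. Suppose that there is no such $k$.

Let $\rho_k$ be the sum of $\bar r(J_k(g))$ over the double cosets $H_kgH_k$ contained in $F\smallsetminus\phi(F)$. For $0\leq j<k$, the map $\phi^j$ takes the $H_{k-j}$-double cosets in $F\smallsetminus\phi(F)$ bijectively to the $H_k$-double cosets in $\phi^j(F)\smallsetminus\phi^{j+1}(F)$. Moreover it takes $J_{k-j}(g)$ isomorphically to $J_k(\phi^j(g))$. Applying \eqref{eq:neumann} to $H_k\cong F$ therefore gives
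\[
\rho_1+\cdots+\rho_k\leq2\,\bar r(F)^2\qquad\text{for all } k.
\]
Hence $\rho_{k_0}=0$ for some $k_0$, and all the groups $J_{k_0}(g)$ with $g\notin\phi(F)$ are cyclic. By Lemma~\ref{lem:finite}, the axes of the loxodromic elements of these groups form finitely many $F$-orbits.

For $k\geq k_0$ we have $J_k(g)\leq J_{k_0}(g)$. So, by our supposition, each tree $T_k$ with $k\geq k_0$ contains one of these axes. The preimage of this axis under the embedding $f^k$ is a line in $T$. There are finitely many orbits of edges and finitely many orbits of axes under consideration. We can thus find an edge $e$ and a loxodromic element $c$, not a proper power, such that for infinitely many $k$ the path $f^k(e)$ lies in the axis of a conjugate of $c$.

Write $\ell$ for translation length in $T$. Choose two such values $k<k'$, with $f^k(e)$ of length at least $3\ell(c)$ and with $j=k'-k\geq r$. After conjugating $c$, we may assume that $f^k(e)$ lies in the axis of $c$. Let $c'$ be a conjugate of $c$ whose axis contains $f^{k'}(e)$.

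The embedding $f^j$ takes the axis of $c$ to the axis of $b=\phi^j(c)$, and it takes periods of $c$ to periods of $b$. Thus $\ell(b)\geq2\ell(c)$, and the axes of $b$ and $c'$ share the path $f^{k'}(e)$, whose length is at least
\[
3\ell(b)\geq \ell(b)+\ell(c')+1.
\]
Let $a$ be whichever of $c'^{\pm1}$ translates along this path in the same direction as $b$, and let $e_0$ be the first edge of the path in that direction. Then $abe_0=bae_0$, so $ab=ba$. Since $c'$ is not a proper power, $b=c'^{\,m}$ for some $m$, and $|m|=\ell(b)/\ell(c)\geq2$. So $\phi^j(c)$ is conjugate to $c^m$, and Lemma~\ref{lem:bs} gives a contradiction.
\end{proof}

\section{A Complex for the Mapping Torus}\label{sec:complex}

Let $G=F\ast_\phi$. The Bass--Serre tree of $G$ has vertex set $G/F$, with one edge from each vertex $x=gF$ to the vertex $x^+=gtF$. We call $x,x^+,x^{++},\ldots$ the \emph{forward ray} from $x$. The function $\tau$ is defined on $G/F$ and increases by $1$ at each step along a forward ray.

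Let $Y$ be the quotient of $G\times T$ by the relations $(gh,p)\sim(g,hp)$ for $h\in F$, and write $[g,p]$ for the class of $(g,p)$. This is a disjoint union of copies $Y_x$ of $T$, indexed by $x\in G/F$. The group $G$ acts on $Y$ with trivial edge stabilisers, and $Y/G=T/F$. By \eqref{eq:push} and Theorem~\ref{thm:mut}(1), the formula
\[
\hat f[g,p]=[gt,f(p)]
\]
defines a map $\hat f:Y\to Y$. It commutes with $G$ and embeds each $Y_x$ in $Y_{x^+}$.

Let $X$ be obtained from $Y\times[0,1]$ by identifying $(y,1)$ with $(\hat f(y),0)$ for all $y$. This is a tree of spaces over the Bass--Serre tree in which all the vertex and edge spaces are trees, so it is simply connected. The edges $\{v\}\times[0,1]$, for $v$ a vertex of $Y$, form the \emph{vertical subgraph} of $X$. Two vertices $v,v'$ lie in the same component of this subgraph if and only if $\hat f^i(v)=\hat f^j(v')$ for some $i,j\geq0$.

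\begin{defn}
Let $K$ be the $2$-complex obtained from $X$ by collapsing each component of the vertical subgraph to a point.
\end{defn}

The complex $K$ is simply connected, and its edges are the edges of $Y$. For each edge $e$ it has one $2$-cell $\sigma_e$, attached along $e\,\hat f(e)^{-1}$. We call $e$ the \emph{top} of $\sigma_e$ and the path $\hat f(e)$ its \emph{bottom}. The top lies in some $Y_x$ and the bottom is a geodesic in $Y_{x^+}$, so no edge occurs twice in the boundary of $\sigma_e$. The action of $G$ on $K$ is cocompact, with trivial edge stabilisers.

\begin{lem}\label{lem:stab}
Every vertex stabiliser of $K$ is an ascending HNN extension of a free group of rank less than $\rank F$.
\end{lem}

\begin{proof}
The map $\hat f$ induces a self-map of the finite set of $G$-orbits of vertices of $Y$. Each vertical component therefore contains a vertex whose orbit is periodic under this self-map. Up to the action of $G$, this vertex is $v=[1,v_0]$ with $v_0\in T$. Let $q$ be the least period, so that $f^q(v_0)=hv_0$ for some $h\in F$. Put $s=t^qh$. Then $\hat f^{q}(v)=sv$, and so $\hat f^{qi}(v)=s^iv$ for all $i\geq 0$.

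The stabiliser of $v$ in $G$ is the stabiliser $B$ of $v_0$ in $F$, which is a proper free factor. Since $B$ fixes $\hat f^q(v)=sv$, we have $s^{-1}Bs\leq B$.

Let $P$ be the stabiliser of the vertical component containing $v$. It contains $B$ and $s$. If $g\in P$, then $\hat f^{i}(gv)=\hat f^{j}(v)$ for some $i,j\geq 0$, and by increasing both we may assume that $q$ divides $j$. Then $\hat f^i(v)$ lies in the orbit of $v$, so $q$ divides $i$ as well. It follows that $g\in s^{j/q}Bs^{-i/q}$, and so $P=\langle B,s\rangle$.

Thus $P$ is a quotient of the ascending HNN extension of $B$ defined by conjugation by $s$. Each element of that extension has the form $s^ibs^{-j}$ with $b\in B$. Since $\tau(s)\neq0$, such an element is trivial in $G$ only if $i=j$ and $b=1$. The quotient map is therefore an isomorphism.
\end{proof}

\section{A Linear Isoperimetric Inequality}\label{sec:iso}

We keep the notation of Sections~\ref{sec:trees} and~\ref{sec:complex}. The plan is to divide a diagram in $K$ into one region for each boundary edge. Because $f$ expands, the area of a region is at most a constant times its perimeter. Apart from a linear number of edges near the boundary, any two regions share boundedly many edges, and by planarity only linearly many pairs of regions share an edge at all.

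\begin{thm}\label{thm:linear}
Suppose that $G$ contains no $\BS(1,m)$ with $m\geq2$, and let $k$ and $C$ be as in Proposition~\ref{prop:overlap}. Then every edge loop of length $n$ in $K$ has area at most
\[
2r\,(2kL^k+6C)\,n .
\]
\end{thm}

\begin{proof}
Let the loop traverse the edges $e_1,\ldots,e_n$, with $e_i\subset Y_{x_i}$, and let $D$ be a van Kampen diagram for it of least area. We speak of the top and bottom of a $2$-cell of $D$ in the obvious sense. Since the boundary of a $2$-cell of $K$ has no repeated edge, no $2$-cell of $D$ lies on both sides of an edge. For the same reason, and because $D$ is reduced,
\begin{equation}\label{eq:reduced}
\text{two $2$-cells of $D$ which share an edge have different images in $K$.}
\end{equation}

\smallskip
\emph{Step 1: a forest in $D$.}
An \emph{arrow} is an edge of $D$ together with a transverse direction, pointing away from either the exterior of $D$ or a $2$-cell which has this edge in its bottom. The arrows pointing away from the exterior correspond to the $n$ positions in the boundary cycle. We call them the \emph{roots} and number them $1,\ldots,n$.

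If an arrow points into a $2$-cell through the top of that cell, its \emph{children} are the arrows pointing out through the bottom of the cell. Any other arrow is a \emph{leaf}.

Each edge of $K$ is the top of just one $2$-cell. So by \eqref{eq:reduced}, no edge of $D$ is the top of two $2$-cells, and each $2$-cell of $D$ has exactly one arrow pointing in through its top. It follows that every arrow other than a root has exactly one parent, and that the $2$-cells of $D$ correspond bijectively to the arrows which are not leaves. If an arrow lies over $Y_x$, then its children lie over $Y_{x^+}$, so $\tau$ increases from parent to child. The arrows therefore form a forest with $n$ roots.

Give the roots \emph{generation} $0$, their children generation $1$, and so on. By induction on $h$, and because $f$ is injective, the descendants of root $i$ of generation $h$ are mapped to distinct edges of the geodesic $\hat f^h(e_i)$.

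\smallskip
\emph{Step 2: the area in terms of the leaves.}
Let $N$ be the number of leaves. At most $N$ arrows have two or more children. Since $f^r(e)$ always has length at least $2$, a chain of successive arrows, each with exactly one child, has at most $r-1$ members. Each maximal such chain ends at the parent of a leaf or of an arrow with several children. Hence
\begin{equation}\label{eq:area}
\Area(D)\leq N+2N(r-1)\leq 2rN .
\end{equation}

\smallskip
\emph{Step 3: young leaves.}
The edge of a leaf has, on each of its two sides, either the exterior or the bottom of a $2$-cell. Reversing a leaf therefore gives another leaf. Call a leaf \emph{young} if it or its reverse has generation less than $k$, and \emph{old} otherwise. There are at most $nL^h$ arrows of generation $h$, so there are at most $2kL^kn$ young leaves.

\smallskip
\emph{Step 4: old leaves of a given type.}
Say that an old leaf has \emph{type} $(i,j)$ if it descends from root $i$ and its reverse descends from root $j$. We claim that $i\neq j$, and that there are at most $C$ old leaves of each type.

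Take an old leaf of type $(i,j)$. Let $h\geq k$ be its generation, let $h'\geq k$ be the generation of its reverse, and let $e\subset Y_x$ be the image of its edge. The two $2$-cells on either side of the leaf map to cells $\sigma_a$ and $\sigma_{a'}$, where $a\subset Y_y$, $a'\subset Y_{y'}$ and $y^+=y'^+=x$. The edge $e$ lies in both $\hat f(a)$ and $\hat f(a')$. If $y=y'$, then $a=a'$ because $\hat f$ is injective on $Y_y$, and this contradicts \eqref{eq:reduced}. So $y\neq y'$.

Now $y$ and $y'$ are the vertices preceding $x$ on the forward rays from $x_i$ and $x_j$. Thus $x$ is the first common vertex of these two rays. In particular $i\neq j$, and $x$, $h$ and $h'$ depend only on $(i,j)$.

Translating by an element of $G$, we may assume that $x=F$, and we identify $Y_x$ with $T$. The vertices lying $k$ steps before $x$ on the two rays have the form $gt^{-k}F$ and $g't^{-k}F$ with $g,g'\in F$. Then $y=gt^{-1}F$ and $y'=g't^{-1}F$, so the condition $y\neq y'$ says that $g^{-1}g'\notin\phi(F)$. Furthermore
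\[
\hat f^h(e_i)\subset \hat f^k\big(Y_{gt^{-k}F}\big)=gT_k
\qquad\text{and likewise}\qquad
\hat f^{h'}(e_j)\subset g'T_k .
\]
By Proposition~\ref{prop:overlap}, the geodesics $\hat f^h(e_i)$ and $\hat f^{h'}(e_j)$ have at most $C$ edges in common. By Step~1, the old leaves of type $(i,j)$ map injectively to these common edges. This proves the claim.

\smallskip
\emph{Step 5: the number of types.}
Let $D^*$ be the planar graph which has a vertex for each $2$-cell of $D$, and an edge for each edge of $D$ separating two $2$-cells. Let $R_i$ be the set of $2$-cells whose top carries root $i$ or a descendant of it. The sets $R_i$ are disjoint, and each non-empty one spans a connected subgraph of $D^*$. An old leaf of type $(i,j)$ gives an edge of $D^*$ from $R_i$ to $R_j$.

Consider the simple graph on $\{1,\ldots,n\}$ in which $i$ and $j$ are adjacent whenever there is an old leaf of type $(i,j)$. Apart from isolated vertices it is a minor of $D^*$. It is therefore planar and has at most $3n$ edges. So at most $6n$ types occur.

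\smallskip
Steps 3, 4 and 5 give $N\leq2kL^kn+6Cn$, and the theorem follows from \eqref{eq:area}.
\end{proof}

It remains to assemble the results.

\begin{proof}[Proof of Theorem~\ref{thm:relhyp}]
Write $G=F\ast_\phi$. Suppose first that $F$ has finite rank, and argue by induction on the rank. If $\phi$ is surjective, as it is in rank $0$, then $G=F\rtimes\Z$ and we take the peripheral collection to be $\{G\}$.

Otherwise construct $K$ as in Section~\ref{sec:complex}. By Theorem~\ref{thm:linear}, Lemma~\ref{lem:stab} and Theorem~\ref{thm:criterion}, the group $G$ is hyperbolic relative to finitely many ascending HNN extensions of free groups of smaller rank. As subgroups of $G$, these contain no $\BS(1,m)$ with $m\geq2$. The inductive hypothesis applies to each of them, and Theorem~\ref{thm:facts}(2) completes the induction.

If $F$ has infinite rank, apply the finite-rank case to the peripheral subgroups given by Theorem~\ref{thm:linton}, and use Theorem~\ref{thm:facts}(2) once more.
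\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G$ is finitely presented and $\delta(n)\preceq2^n$. In finite rank this is Lemma~\ref{lem:upper}. In general it follows from that lemma, Theorem~\ref{thm:linton} and Theorem~\ref{thm:facts}(1). Together with Proposition~\ref{prop:lower}, this proves (1).

Suppose now that $G$ contains no $\BS(1,m)$ with $m\geq2$, and take the peripheral subgroups given by Theorem~\ref{thm:relhyp}. By Theorem~\ref{thm:fbc} each of them satisfies a quadratic isoperimetric inequality, so $\delta(n)\preceq n^2$ by Theorem~\ref{thm:facts}(1). If $G$ contains $\Z^2$, then $\delta(n)\succeq n^2$, which proves (2). If it does not, then Theorem~\ref{thm:fbc} shows that every peripheral subgroup is hyperbolic. Theorem~\ref{thm:facts}(1) then gives (3).
\end{proof}

Since Theorem~\ref{thm:main} places no restriction on the rank, it also applies to subgroups.

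\begin{cor}
Every finitely generated subgroup of an ascending HNN extension of a free group has linear, quadratic or exponential Dehn function, according to the three cases of Theorem~\ref{thm:main}.
\end{cor}

\begin{proof}
Let $H\leq F\ast_\phi$ be finitely generated. If $\tau(H)=0$, then $H$ is conjugate into $F$ and so is free. Otherwise choose $s\in H$ such that $\tau(s)=k>0$ generates $\tau(H)$. After conjugating $H$ by a power of $t$, we may assume that $s\in t^kF$. Then $s^{-1}Fs\leq F$ and $\ker\tau=\bigcup_{i\geq0}s^iFs^{-i}$. Hence $H$ is the ascending HNN extension of the free group $H\cap F$ with stable letter $s$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
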